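# The Efficient Information in High-Dimensional Logistic Regression Is a *Decoding* Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** The p-values of a logistic regression are meant to be valid for the covariates at hand, and classical theory says that the Fisher information dictates the best power of a valid test. When the number $p$ of variables is proportional to the sample size $n$, the likelihood-ratio test can be rescaled so that its level is correct *on average* over a Gaussian design. We determine exactly what any test can achieve if it must remain valid *given* the design.

Let $p/n\to\kappa$, with Gaussian covariates and signal strength $\gamma>0$. The optimal local power for testing one coefficient is that of a Gaussian shift experiment with information $I_*(\kappa,\gamma)$. This constant comes from a scalar equation and is strictly smaller than the Fisher information. A procedure that knows neither the covariance nor the signal strength attains it. The information jumps to zero at a threshold $\kappa_c(\gamma)$, which lies strictly below the threshold for existence of the maximum likelihood estimate. Beyond $\kappa_c$, no valid test, whatever its running time, can guarantee nontrivial power against effects of size $n^{-1/2}$. The constant $I_*$ is the error that message passing makes in recovering the responses from the sufficient statistics. An algorithmic threshold for one problem is thus an information-theoretic threshold for another.

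Finally, the converse extends to arbitrary nuisance designs: every low-degree decoder of the responses with controlled coefficients limits the power of every valid test.

## 1 Introduction

Logistic regression is the default way of asking whether a variable matters for a binary outcome once other variables are accounted for. Classical theory makes two promises about the answer. The p-value is valid for the covariates that were actually observed, and the test is as powerful as a valid test can be. This paper finds what becomes of these promises in high dimensions.

### 1.1 Binary regression and validity given the design

We observe a design $X\in\mathbb R^{n\times p}$ with rows $X_i$, and conditionally independent responses $y_i\in\{0,1\}$ with
$$\mathbb P(y_i=1\mid X)=\sigma(X_i^\top\beta),\qquad \sigma=\rho',\qquad \rho(u)=\log(1+e^u).$$
The hypothesis is $\beta_1=0$, and the other coefficients are nuisance parameters. The design carries no information about $\beta$, so classical theory holds it fixed. For bounded $p$, Wilks' theorem gives the likelihood-ratio test the right level conditionally on $X$.

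Sur, Chen and Candès [1] discovered that Wilks' theorem fails when $p/n\to\kappa>0$. They found a rescaled chi-square limit at $\beta=0$, and named the absence of signal as the main limitation of their work. Later papers [2, 3] allow signal, but compute probabilities over both $y$ and a Gaussian $X$. A test calibrated in this way may be liberal for some designs and conservative for others.

Two questions remain. Can the classical guarantee be kept at all? If so, how much power is available?

### 1.2 The Fisher information bound

Let $X_{-1}$ be the design without its first column. The sufficient statistic for the nuisance parameters is $T=X_{-1}^\top y$. Put $\Omega=\operatorname{diag}(\sigma'(X_i^\top\beta))$. For a tested covariate of unit conditional variance, the efficient Fisher information per observation is asymptotically
$$\frac1n\operatorname{Tr}\Big(\Omega-\Omega X_{-1}(X_{-1}^\top\Omega X_{-1})^{-1}X_{-1}^\top\Omega\Big)=\min_{f\text{ affine}}\frac1n\,\mathbb E\big[\|y-f(T)\|^2\mid X\big].\tag{1}$$
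It is therefore the error of the best *affine* decoder of $y$ from $T$. It stays positive for every $\kappa<1$.

### 1.3 The conditional likelihood?

Since Neyman and Scott [11] it has been known that the Fisher information can be too optimistic when nuisance parameters are numerous. For matched sets, the remedy is to condition on $T$ [12]. The information then becomes the right side of (1), minimized over *all* functions $f$. With continuous covariates, however, $T$ determines $y$, and this quantity is zero already for $p=2$.

Neither classical answer is right in our regime. We show that the correct information lies between them, and is governed by *polynomial* decoders of large but bounded degree.

## 2 Main results

### 2.1 Modelling assumptions

Let $p/n\to\kappa\in(0,1)$. The rows of $X$ are i.i.d. $\mathcal N(0,\Sigma)$, where $\Sigma=\Sigma(n)$ is any positive definite matrix. Let $\tau^2=1/(\Sigma^{-1})_{11}$ be the variance of the first covariate given the others. For a signal strength $\gamma>0$ and an effect size $t\in\mathbb R$, set
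$$\mathcal B_n(t)=\big\{\beta:\ \sqrt n\,\tau\beta_1=t,\ \ |\beta^\top\Sigma\beta-\gamma^2|\le n^{-1/4}\big\}.$$
A test is a function $\varphi(X,y)\in[0,1]$. Fix $\alpha\in(0,1)$ and write $z_\alpha=\Phi^{-1}(1-\alpha)$.

**Definition 1.** A sequence of tests has *conditional level* $\alpha$ if
$$\sup_{\beta\in\mathcal B_n(0)}\mathbb E\big(\mathbb E_\beta[\varphi\mid X]-\alpha\big)_+\to0 .$$

This is a weak form of the classical guarantee. It concerns a single signal strength, and it tolerates rare bad designs, which may depend on $\beta$. Every test that is valid for fixed designs satisfies it.

### 2.2 A scalar equation

Let $\Theta\sim\mathcal N(0,\gamma^2)$ and $Y\mid\Theta\sim\mathsf{Bernoulli}(\sigma(\Theta))$, and let $B$ be an independent standard Brownian motion. For $q\ge0$, define
$$\mu_q=\mathbb E[Y\mid\Theta,\,qY+B_q]=\sigma\big(\Theta+B_q+q(Y-\tfrac12)\big),\qquad I(q)=\mathbb E(Y-\mu_q)^2 .$$
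The function $qI(q)$ vanishes at $0$ and at $\infty$. Put
$$\kappa_c(\gamma)=\max_{q\ge0}\,qI(q).$$
If $\kappa\le\kappa_c(\gamma)$, let $q_*$ be the smallest solution of
$$qI(q)=\kappa,\tag{2}$$
and set $I_*=I(q_*)>0$. If $\kappa>\kappa_c(\gamma)$, set $q_*=\infty$ and $I_*=0$.

### 2.3 Main result

**Theorem 1.** *Fix $\kappa\in(0,1)$, $\gamma>0$ and $t\in\mathbb R$.*

*(a) Every sequence of tests of conditional level $\alpha$ obeys*
$$\limsup_{n\to\infty}\ \inf_{\beta\in\mathcal B_n(t)}\mathbb E_\beta\varphi\ \le\ \Phi\big(|t|\sqrt{I_*}-z_\alpha\big).\tag{3}$$
*The tests may depend on $\Sigma$ and $\gamma$. The bound persists if $\mathcal B_n(0)$ and $\mathcal B_n(t)$ are both intersected with a ball $\|\Sigma^{1/2}(\beta-\beta^0)\|\le\varrho$ of any fixed radius $\varrho>0$, where $\beta^0$ is known, $\beta^0_1=0$ and $\|\Sigma^{1/2}\beta^0\|=\gamma$.*

*(b) There are statistics $\hat\beta_1$ and $\hat s$, depending on none of $\Sigma,\gamma,t$, with the following property. If $\kappa\le\kappa_c(\gamma)$, then along every sequence $\beta\in\mathcal B_n(t)$,*
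$$\sup_{x}\Big|\mathbb P\Big(\frac{\hat\beta_1-\beta_1}{\hat s}\le x\ \Big|\ X\Big)-\Phi(x)\Big|\xrightarrow{\ \mathbb P\ }0,\qquad n\tau^2\hat s^2\xrightarrow{\ \mathbb P\ }\frac1{I_*}.$$
*Hence the one-sided test based on $\hat\beta_1/\hat s$ has conditional level $\alpha$ and attains (3).*

For $\kappa>\kappa_c$ the right side of (3) is $\alpha$, which the constant test attains. So (3) is the exact power envelope for all $\kappa$ and $\gamma$.

### 2.4 When is inference possible?

The information is positive at $\kappa_c$ and zero just above it. The transition is therefore discontinuous.

It also differs from the known transition for the maximum likelihood estimate (MLE). Candès and Sur [4] proved that the MLE exists with probability tending to one when $\kappa$ is below
$$\kappa_{\rm MLE}(\gamma)=\min_{s\in\mathbb R}\mathbb E\big(G-s(2Y-1)\Theta\big)_+^2,$$
and with probability tending to zero above it. Here $G$ is an independent standard normal variable.

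**Proposition 1.** *For every $\gamma$, $\kappa_c(\gamma)<\kappa_{\rm MLE}(\gamma)$.*

The proof is in Appendix A. As $\gamma\to0$, numerical integration gives $\kappa_c\approx0.48$, while $\kappa_{\rm MLE}\to1/2$.

**Corollary 1.**

*(i) (Fixed designs.) Given $X$, let $\mathsf{Pow}(X)$ be the largest worst-case power over $\mathcal B_n(t)$ of a test whose size over $\mathcal B_n(0)$ is at most $\alpha$. Then $\mathsf{Pow}(X)\le\Phi(|t|\sqrt{I_*}-z_\alpha)+o_{\mathbb P}(1)$.*

*(ii) (Estimators.) Suppose that, for all $t$ and all sequences in $\mathcal B_n(t)$, the law of $\sqrt n\tau(\tilde\beta_1-\beta_1)$ given $X$ converges in probability to $\mathcal N(0,v)$, with $0<v<\infty$. Then $\kappa\le\kappa_c$ and $v\ge1/I_*$.*

*(iii) (Recalibrated tests.) If $\kappa_c<\kappa<\kappa_{\rm MLE}$, the adjusted Wald test of [2, 3] does not have conditional level $\alpha$.*

*Proof.* (i) On the event that $\mathsf{Pow}(X)$ exceeds the bound by $\epsilon$, use a measurably chosen maximin test. Elsewhere use the test of Theorem 1(b), or the constant test if $I_*=0$. The combination has conditional level $\alpha$, so (3) forces the probability of the event to vanish.

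(ii) Apply (3) to the test that rejects when $\sqrt n\tau\tilde\beta_1>z_\alpha\sqrt v$.

(iii) By [3, Theorem 3.1], $\sqrt n\tau\hat\beta_1^{\rm MLE}$ converges unconditionally to $\mathcal N(\alpha_\star t,\sigma_\star^2)$ along every sequence in $\mathcal B_n(t)$, for positive constants $\alpha_\star,\sigma_\star$. The adjusted test thus has limiting power above $\alpha$, which (3) forbids. ∎

Part (iii) carries over to any test that agrees with the adjusted Wald test under the null with probability tending to one. The rescaled likelihood-ratio test is such a test [2, 3].

### 2.5 Extension to arbitrary designs

Part (a) of Theorem 1 comes from a principle that assumes nothing about the nuisance covariates. Let $A\in\mathbb R^{n\times m}$ be any deterministic matrix, scaled so that $\|A\|\le1$, and let $\theta^0\in\mathbb R^n$ be any offset. The tested covariate is $\xi\sim\mathcal N(0,\mathrm{Id}_n)$. Under $\mathbb P_{t,b}$ the responses are independent given $\xi$, with
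$$\mathbb P_{t,b}(y_i=1\mid\xi)=\sigma\big(\theta_i^0+(Ab)_i+t\xi_i/\sqrt n\big).$$
Put $T=A^\top y$ and $\pi_\delta=\mathcal N(0,\delta^2\mathrm{Id}_m)$.

**Definition 2.** A *$(D,C)$-decoder* is a polynomial map $f:\mathbb R^m\to\mathbb R^n$ of degree at most $D$ such that $\|\mathbb E_{0,0}\nabla^kf(T)\|_{\rm F}^2\le Cn$ for $0\le k\le D$. Its *error* is $n^{-1}\mathbb E_{0,0}\|y-f(T)\|^2$.

**Theorem 2.** *For all $D\ge1$ and $C>0$ there is a constant $C'$ such that the following holds. Consider any sequence $(A,\theta^0)$ admitting $(D,C)$-decoders of error at most $\mathcal E$. Fix $\delta\in(0,1]$. If the tests $\varphi(\xi,y)$ obey*
$$\int\mathbb E\big(\mathbb E_{0,b}[\varphi\mid\xi]-\alpha\big)_+\,\pi_\delta(db)\to0,\tag{4}$$
*then for every $t$,*
$$\limsup_{n\to\infty}\int\mathbb E_{t,b}\,\varphi\ \pi_\delta(db)\le\Phi\big(|t|\sqrt{\mathcal E+C'\delta}-z_\alpha\big).$$

Affine decoders give the bound (1). For matched sets of bounded size, $\mathbb E[y\mid T]$ is a polynomial of bounded degree, and we recover the conditional-likelihood bound. As a third example, give each block of $k$ observations one nuisance covariate, with values proportional to $1,2,\dots,2^{k-1}$. Interpolation then yields a decoder with no error. The information is zero, although $m/n=1/k$ is as small as we please.

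### 2.6 Reduction to independent covariates

Return to the Gaussian model. Let $V$ be the column space of $X_{-1}$, and $P$ the orthogonal projection onto $V$. Regress the first covariate on the others and whiten the others. This produces an $n\times p$ matrix $(\xi,W)$ with i.i.d. standard normal entries, such that the columns of $W$ span $V$ and
$$X_{\cdot1}-\tau\xi\in V,\qquad X\beta=t\xi/\sqrt n+W\eta,\qquad\beta^\top\Sigma\beta=\|\eta\|^2+t^2/n.\tag{5}$$
The maps $X\mapsto(\xi,W)$ and $\beta\mapsto(t,\eta)$ are linear bijections. We use these coordinates throughout.

### 2.7 Proof architecture

**Step 1: decoders limit power (Section 4).** Under the alternative, $\xi$ is shifted in the direction of the residual $y-\sigma(\theta)$, where $\theta$ is the nuisance predictor. A conditionally valid test keeps its level when $\xi$ is shifted by any function of the nuisance parameter of bounded norm. Given $y$, such a shift is indistinguishable from its posterior mean. We show that every decoder is nearly a posterior mean. Only the undecoded part of $y$ can then separate the hypotheses.

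**Step 2: message passing supplies decoders (Section 5).** For Gaussian designs, a polynomial version of approximate message passing has error close to $I_*$.

**Step 3: the decoding residual is an efficient score (Section 6).** Message passing started at the true $\theta$ leaves a conditionally centered residual. We start it at a posterior sample instead, and prove that it forgets its starting point.

### 2.8 Comparisons with the classical regime

By the Marchenko–Pastur equation, (1) converges to $\kappa/q_F$. Here $q_F$ solves (2) with $I(q)$ replaced by
$$I_{\rm lin}(q)=\mathbb E\,\frac{\sigma'(\Theta)}{1+q\sigma'(\Theta)} .$$
This is the error of the best predictor of $Y$ that is affine in $qY+B_q$ given $\Theta$. Thus $I(q)<I_{\rm lin}(q)$ for $q>0$. Since $qI_{\rm lin}(q)$ is increasing, $q_*>q_F$. The Fisher information therefore overstates the available information for every $\kappa>0$. Both quantities tend to $\mathbb E\sigma'(\Theta)$ as $\kappa\to0$.

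### 2.9 Prior art

The closest works are [1–4], which describe the MLE and the likelihood-ratio test. A recent extension to penalized fits is [5]. Conditional normality of M-estimators in *linear* models is proved in [7]. For arbitrary fixed designs, [6] finds the worst-case order of the logistic likelihood ratio for the whole parameter vector. None of these papers bounds the power of all tests.

Known optimality results in the proportional regime concern estimation error averaged over the design, either among convex M-estimators [8] or under a prior [9]. Under sparsity, the classical bound is attainable [10]. We know of no earlier sharp bound for conditional inference in dense logistic regression, nor of the transition at $\kappa_c$ as a limit on inference.

Several ideas come from the literature on incidental parameters. Higher derivatives of the likelihood were introduced by Bhattacharyya [13]. Waterman and Lindsay [14], and Bonhomme, Jochmans and Weidner [15], project scores off them to reduce bias. In exponential families this amounts to projecting off powers of the sufficient statistic. We use these derivatives to prove a converse. The iteration in Lemma 5 is the approximate functional differencing of Dhaene and Weidner [16]. The residual $Y-\mu_q$ is the conditional score of Stefanski and Carroll [17].

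Equations of the form (2) are familiar from multiuser detection [18]. Our iterations are instances of orthogonal, or vector, approximate message passing [19, 20]. The link between message passing and low-degree polynomials is developed in [21]. Unlike most uses of such polynomials, ours involves no computational conjecture.

### 2.10 Notations

Scalar functions and products act on vectors entrywise. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_{\rm F}$ for the Frobenius norm of a matrix or tensor. Constants implicit in $O(\cdot)$ and $\lesssim$ do not depend on $n$. We fix a smooth, odd, bounded function $\chi$ with $0\le\chi'\le1$ and $\chi(x)=x$ on $[-1,1]$, and put $\chi_\ell(x)=\ell\chi(x/\ell)$.

## 3 Preliminaries

In the scalar model of Section 2.2, define
$$\Psi_q=Y-\mu_q,\qquad v_q=\mu_q(1-\mu_q),\qquad\zeta_q=B_q+\frac{\Psi_q}{I(q)},\qquad a(q)=\frac1{I(q)}-q.$$
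The *variance map* and its orbit are
$$\mathcal V(q)=\frac{\kappa}{1-\kappa}\,a(q),\qquad q_0=0,\qquad q_{k+1}=\mathcal V(q_k),\qquad I_k=I(q_k).$$

**Lemma 1.**

*(i) $\mathbb E[\Psi_q\mid\Theta]=0$ and $\mathbb Ev_q=I(q)$. For $q\le q'$, $\mathbb E\Psi_q\Psi_{q'}=I(q')$ and $\mathbb E\zeta_q\zeta_{q'}=a(q)$.*

*(ii) $I$ is smooth in $(q,\gamma)$, and $a'(q)=\mathbb E(1-v_q/I(q))^2>0$.*

*(iii) $q_k\uparrow q_*$ and $I_k\downarrow I_*$. If $\kappa\le\kappa_c$, then $\prod_{k<K}\mathcal V'(q_k)\to0$ as $K\to\infty$.*

The proof is in Appendix A. We also use two published results.

**Lemma 2** (Brascamp–Lieb [23]). *If a probability density is proportional to $e^{-U}$ with $\nabla^2U\succeq\lambda\,\mathrm{Id}$ and $\lambda>0$, then $\operatorname{Var}(g)\le\lambda^{-1}\mathbb E\|\nabla g\|^2$ for all smooth $g$.*

**Lemma 3** (State evolution [22, Theorem 2.3 and Remark 2.4]). *Let $M$ be a symmetric $n\times n$ matrix whose law is invariant under orthogonal conjugation. Suppose that, almost surely, its spectral distribution converges to a compactly supported law with mean $0$ and variance $\varsigma$, and its extreme eigenvalues converge to the ends of the support. Let $E\in\mathbb R^{n\times d}$ be independent of $M$, with empirical row distribution converging in $W_2$ to the law of a vector $\mathsf E$. For Lipschitz $C^1$ functions $\phi_k$ applied to rows, set*
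$$z^{k+1}=M\phi_k(z^1,\dots,z^k,E),\qquad k\ge0.$$
*Let $(Z_k)$ be centered Gaussian and independent of $\mathsf E$, with $\mathbb EZ_{k+1}Z_{l+1}=\varsigma\,\mathbb E\phi_k\phi_l$, the functions being evaluated at $(Z,\mathsf E)$. Suppose that $\mathbb E\,\partial_{z_l}\phi_k=0$ for all $l\le k$. Then the empirical row distribution of $(z^1,\dots,z^k,E)$ converges in $W_2$ to the law of $(Z_1,\dots,Z_k,\mathsf E)$.*

This is the case of the cited theorem in which the Onsager terms vanish. Passing to subsequences, we may read both $W_2$ limits as limits in probability.

## 4 Decoders limit power

This section proves Theorem 2. Draw $b\sim\pi_\delta$, set $\theta=\theta^0+Ab$, and draw $y$ from
$$p_b(y)=\prod_ie^{\theta_iy_i-\rho(\theta_i)}.$$
Let $\xi$ be independent of $(b,y)$, and write $\mathbb E$ for this joint law. The posterior density of $b$ is proportional to
$$\exp\Big(b^\top T-\sum_i\rho(\theta_i)-\frac{\|b\|^2}{2\delta^2}\Big).$$
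Lemma 2 applies with $\lambda=1$ to the prior, to the posterior, and to all exponential tilts of the posterior.

### 4.1 Decoders are nearly posterior means

**Lemma 4.** *There is a function $h(b)\in\mathbb R^n$ with*
$$\mathbb E\|h\|^2\le eC\delta^{-2D}n,\qquad\mathbb E\big\|y-\mathbb E[h\mid y]\big\|^2\le(\mathcal E+C_1\delta)\,n,$$
*where $C_1$ depends only on $D$ and $C$.*

*Proof.* Let $f$ be the decoder and $c_k=\mathbb E_{0,0}\nabla^kf(T)/k!$. Define a vector-valued differential operator and a vector-valued function by
$$\mathcal L=\sum_{k\le D}\langle c_k,\nabla_b^k\rangle,\qquad F(b,y)=\frac{\mathcal Lp_b(y)}{p_b(y)}.$$
We establish three properties of $F$.

*First, $F(0,y)=f(T)$.* Let $T'$ be an independent copy of $T$ under $\mathbb P_{0,0}$, and write $\mathbb E'$ for the average over $T'$. Taylor's formula gives $\mathcal L=\mathbb E'f(T'+\nabla_b)$. For smooth $g$ we have $f(T'+\nabla)g(0)=f(\nabla)[e^{b^\top T'}g](0)$. Take $g(b)=p_b(y)/p_0(y)=e^{b^\top T}/\mathbb E'e^{b^\top T'}$ and average over $T'$. This gives $F(0,y)=f(\nabla)e^{b^\top T}|_{b=0}=f(T)$.

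*Second, $\mathbb E[F\mid y]=\mathbb E[h\mid y]$ for a suitable $h$.* Let $\mathrm{He}_k$ be the $k$th Hermite tensor, and put
$$h(b)=\sum_{k\le D}\delta^{-k}\langle c_k,\mathrm{He}_k(b/\delta)\rangle.$$
Integration by parts gives $\int\mathcal Lp_b(y)\,\pi_\delta(db)=\int h(b)p_b(y)\,\pi_\delta(db)$, which is the claim. Moreover $\mathbb E\|h\|^2=\sum_kk!\,\delta^{-2k}\|c_k\|_{\rm F}^2\le eC\delta^{-2D}n$.

*Third, the error of $F$ varies slowly with $b$.* Since $\nabla_b=A^\top\nabla_\theta$ and $\|A\|\le1$, we can write $\mathcal L=\sum_{|\nu|\le D}a_\nu\partial_\theta^\nu$, with multi-indices $\nu$ and
$$\sum_\nu\|a_\nu\|^2\le\sum_kk!\,\|c_k\|_{\rm F}^2\le eCn.$$
The ratio $S_\nu=\partial_\theta^\nu p_b/p_b$ is a product, over $j\in\operatorname{supp}\nu$, of polynomials in $y_j$ and $\sigma(\theta_j)$. Each factor has mean zero given $b$. The ratios of order one are $y_j-\sigma(\theta_j)$. Therefore
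$$y-F(b,y)=\sigma(\theta)-a_0+\sum_{\nu\ne0}a'_\nu S_\nu,\qquad\sum_\nu\|a_\nu'\|^2\lesssim n,$$
with coefficients that do not depend on $b$.

Now $\mathbb E[S_\nu S_{\nu'}\mid b]$ vanishes unless $\nu$ and $\nu'$ have the same support. In that case it is a Lipschitz function of the at most $D$ coordinates $\theta_j$ in the support. Each support is shared by at most $D^D$ multi-indices. Hence, with constants depending only on $D$ and $C$,
$$\Big|\mathbb E\big[\|y-F\|^2\mid b\big]-\mathbb E_{0,0}\|y-f(T)\|^2\Big|\lesssim\sqrt n\,\|Ab\|+\sum_{\nu\ne0}\|a'_\nu\|^2\sum_{j\in\operatorname{supp}\nu}|(Ab)_j|.$$
Since $\mathbb E(Ab)_j^2\le\delta^2$, we get $\mathbb E\|y-F\|^2\le(\mathcal E+C_1\delta)n$. Jensen's inequality and the second property finish the proof. ∎

### 4.2 A regular surrogate

**Lemma 5.** *There is a function $H(b)\in\mathbb R^n$, with entries and Lipschitz constant $O(1)$, such that $R(y)=y-\mathbb E[H\mid y]$ obeys*
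$$\|R\|^2/n\le\mathcal E+(C_1+1)\delta+o_{\mathbb P}(1).$$

*Proof.* Let $\mathcal K=\mathbb E[\,\cdot\mid y]$, acting on square-integrable functions of $b$. Its adjoint is $\mathcal K^*=\mathbb E[\,\cdot\mid b]$, acting on functions of $y$. The operator $\mathcal Q=\mathcal K\mathcal K^*$ is self-adjoint with spectrum in $[0,1]$. Set
$$H=\mathcal K^*\sum_{l<N}(1-\mathcal Q)^ly,\qquad\text{so that}\qquad R=(1-\mathcal Q)^Ny.$$
The entries of $H$ and $R$ are bounded by $2^N$. We have $\|(1-\mathcal Q)^N\mathcal K\|^2\le\max_{x\in[0,1]}x(1-x)^{2N}\le1/(2N)$. Consequently
$$\|R\|_{L^2}\le\|y-\mathcal Kh\|_{L^2}+\|h\|_{L^2}/\sqrt{2N}.$$
By Lemma 4, some $N$ independent of $n$ gives $\mathbb E\|R\|^2\le(\mathcal E+(C_1+1)\delta)n$.

For a function $J(y)$, let $\Delta J(y)$ be the matrix whose $j$th column is the change in $J$ when $y_j$ is flipped. Call $J$ *regular* if $\sup_y\|\Delta J(y)\|=O(1)$. The Efron–Stein inequality then gives $\|\operatorname{Cov}(J\mid b)\|=O(1)$. We need two facts.

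* *If $J$ is regular, then $\mathcal K^*J$ is $O(1)$-Lipschitz.* Its Jacobian is $\operatorname{Cov}(J,T\mid b)$, which is bounded by the Cauchy–Schwarz inequality.

* *If $g(b)$ is $O(1)$-Lipschitz, then $\mathcal Kg$ is regular.* Flipping $y_j$ multiplies the posterior density by $\omega_j=e^{\pm(Ab)_j}/\mathbb E[e^{\pm(Ab)_j}\mid y]$. Thus $\Delta\mathcal Kg=\operatorname{Cov}(g,\omega\mid y)$. By Lemma 2, the posterior cumulant generating function of $(Ab)_j$ has second derivative at most $1$, so $\mathbb E[\omega_j^2\mid y]\le e$. Lemma 2 now gives
$$\operatorname{Var}(x^\top\omega\mid y)\le\sum_jx_j^2\,\mathbb E[\omega_j^2\mid y]\le e\|x\|^2,$$
and also $\|\operatorname{Cov}(g\mid y)\|=O(1)$. Apply the Cauchy–Schwarz inequality again.

The identity map $y$ is regular. By induction, $H$ is $O(1)$-Lipschitz and $R$ is regular.

Finally, $\Delta_j\|R\|^2=2R^\top\Delta_jR+\|\Delta_jR\|^2$, so $\|R\|^2/\sqrt n$ is regular. Its variance given $b$ is therefore $O(1)$, and its mean given $b$ is $O(1)$-Lipschitz. By Lemma 2 its total variance is $O(1)$. Hence $\|R\|^2/n$ concentrates around its mean. ∎

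### 4.3 Proof of Theorem 2

Define two shifts of bounded norm and the corresponding Gaussian likelihood ratios:
$$w_0=\frac{t\,(H(b)-\sigma(\theta))}{\sqrt n},\qquad w_1=\frac{t\,(y-\sigma(\theta))}{\sqrt n},\qquad L_k=e^{\xi^\top w_k-\|w_k\|^2/2}.$$
Then $\mathbb EL_k=1$, $\mathbb EL_k^2=O(1)$, and $\mathbb E[\varphi L_k]=\mathbb E\varphi(\xi+w_k,y)$.

*The null.* The variable $L_0$ is a function of $(\xi,b)$ alone. Hence (4) and the Cauchy–Schwarz inequality give
$$\mathbb E\varphi(\xi+w_0,y)=\mathbb E\big[\mathbb E_{0,b}[\varphi\mid\xi]\,L_0\big]\le\alpha+o(1).\tag{6}$$

*The alternative.* The average power equals $\mathbb E[\varphi L]$, where $L=d\mathbb P_{t,b}/d\mathbb P_{0,b}$. A Taylor expansion and Chebyshev's inequality give
$$\log L=\xi^\top w_1-\frac{t^2}{2n}\sum_i\sigma'(\theta_i)\xi_i^2+o_{\mathbb P}(1)=\log L_1+o_{\mathbb P}(1).\tag{7}$$
Both ratios have mean one, so $\mathbb E|L-L_1|=2\,\mathbb E(L_1-L)_+\to0$. The average power is thus $\mathbb E\varphi(\xi+w_1,y)+o(1)$.

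*Replacing the shifts by their posterior means.* We use Ingster's second-moment method [24]. Let $\bar w_k=\mathbb E[w_k\mid y]$, and let $d,d'$ be copies of $w_k-\bar w_k$ that are independent given $y$. Given $y$, the $\chi^2$ divergence of the law of $\xi+w_k$ from that of $\xi+\bar w_k$ is
$$\mathbb E\big[e^{d^\top d'}-1\mid y\big]\lesssim\mathbb E\big[(d^\top d')^2\mid y\big]^{1/2}=\|\operatorname{Cov}(w_k\mid y)\|_{\rm F}\lesssim n^{-1/2}.$$
The last step is Lemma 2, since $w_k\in\mathbb R^n$ is $O(n^{-1/2})$-Lipschitz in $b$. So we may replace $w_k$ by $\bar w_k$, both in (6) and in the power, at a cost of $o(1)$.

*Conclusion.* Given $y$, we are now testing between two standard Gaussian vectors whose means are at distance $\|\bar w_1-\bar w_0\|=|t|\,\|R\|/\sqrt n$. Let $\alpha(y)=\mathbb E[\varphi(\xi+\bar w_0,y)\mid y]$. By the Neyman–Pearson lemma, the power given $y$ is at most
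$$\Phi\big(\Phi^{-1}(\alpha(y))+|t|\,\|R\|/\sqrt n\big).$$
For $s\ge0$, the map $x\mapsto\Phi(\Phi^{-1}(x)+s)$ is increasing and concave. Lemma 5, Jensen's inequality and (6) prove the theorem with $C'=C_1+1$. ∎

## 5 Decoders for Gaussian designs

**Proposition 2.** *Fix $\kappa$, $\gamma$ and $\epsilon>0$. There exist $D$, $C$ and a neighborhood of $\gamma$ with the following property. Let $A\in\mathbb R^{n\times m}$ have i.i.d. $\mathcal N(0,1/(4n))$ entries, with $m/n\to\kappa$. Let $\theta^0\sim\mathcal N(0,\gamma_n^2\mathrm{Id})$ be independent of $A$, where $\gamma_n$ converges to a point of the neighborhood. Then, with probability at least $1-\epsilon-o(1)$, we have $\|A\|\le1$, and $(A,\theta^0)$ admits a $(D,C)$-decoder of error at most $I_*(\kappa,\gamma)+\epsilon$.*

In the proof, $y$ is drawn from $\mathbb P_{0,0}$. Thus $(y,\theta^0)$ is independent of $A$.

### 5.1 The recursion

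The limiting spectral law $\lambda$ of $AA^\top$ has an atom of mass $1-\kappa$ at zero. The rest of its mass lies in a compact subinterval of $(0,1)$. Choose a polynomial $r$ with $r(0)=0$ and $\int r\,d\lambda=1$ that is close to $1/\kappa$ on this interval. Then $\varsigma=\int(r-1)^2d\lambda$ is as close as we wish to $(1-\kappa)/\kappa$.

Given polynomials $g_0,\dots,g_K$, start from $x^0=g_0(\theta^0)$ and set
$$u^{k+1}=x^k+r(AA^\top)(y-x^k),\qquad x^k=g_k(u^k,\theta^0)-d_ku^k,\qquad f=g_K(u^K,\theta^0).\tag{8}$$
Because $r(0)=0$, the responses enter only through $T=A^\top y$. So $f$ is a polynomial in $T$ of bounded degree.

The constants $d_k$ come from a scalar recursion. Let $s_1=\varsigma\,\mathbb E(Y-g_0(\Theta))^2$ and
$$U_k=Y+\sqrt{s_k}\,G,\qquad d_k=\mathbb E\,\partial_ug_k(U_k,\Theta),\qquad s_{k+1}=\varsigma\,\mathbb E\big(Y-g_k(U_k,\Theta)+d_kU_k\big)^2.\tag{9}$$
Put $\mathcal E_K=\mathbb E(Y-g_K(U_K,\Theta))^2$.

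### 5.2 Choice of the polynomials

Consider first the ideal choices $\varsigma=(1-\kappa)/\kappa$, $g_0=\sigma$ and
$$g_k(u,\theta)=\frac{\sigma(\theta+q(u-\frac12))}{1-qI(q)},\qquad q=1/s_k,\quad 1\le k<K.$$
Identify $B_q$ with $\sqrt q\,G$. Then $d_k=qI(q)/(1-qI(q))$ and $Y-g_k+d_kU_k=\zeta_q/a(q)$. Lemma 1 gives $1/s_1=q_1$ and $1/s_{k+1}=\mathcal V(1/s_k)$. Taking the posterior mean for $g_K$ gives $\mathcal E_K=I_K$, which tends to $I_*$.

The law of $(U_k,\Theta)$ has exponential moments, so polynomials are dense in its $L^2$ space. Also $d_k=\mathbb E[Gg_k]/\sqrt{s_k}$ is continuous on that space. Approximating step by step, we can choose $K$, $r$ and polynomials $g_k$ with $\mathcal E_K<I_*+\epsilon/2$.

Fix these choices. The quantities in (9) are continuous in the signal strength. So the same inequality holds, with bounded $d_k$, on a neighborhood of $\gamma$. We evaluate (9) at $\lim\gamma_n$.

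### 5.3 Moment bounds

A *diagram* is a finite connected bipartite multigraph with row vertices and column vertices. Assign a row index to each row vertex and a column index to each column vertex. Multiply the entries $A_{ij}$ over the edges, together with a monomial in $(y_i,\theta_i^0)$ at each row vertex. The *value* of the diagram is the sum over all assignments.

Every diagram has expected value $O(n)$. Indeed, the expectation vanishes if the number of edges is odd. If there are $2l$ edges, each pairing in Wick's formula contributes a factor $(4n)^{-l}$. It also identifies vertices, producing a connected graph with at most $l$ edges, and hence at most $l+1$ free indices.

By (8), $u_i^k$ and $f_i$ are fixed linear combinations of trees rooted at $i$, with variables $T_j=\sum_{i'}A_{i'j}y_{i'}$ placed at column vertices. The sums $\sum_i(u_i^k)^{2l}$ and $\sum_if_i^{2l}$ glue such trees at the root. Differentiation in $T$ removes some of the variables $T_j$. The sum $\|\nabla^lf(T)\|_{\rm F}^2$ then glues two trees at the root and at the vertices where variables were removed. All three sums are therefore combinations of diagrams, and for every $l$,
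$$\mathbb E\sum_i(u_i^k)^{2l}+\mathbb E\sum_if_i^{2l}+\mathbb E\|\nabla^lf(T)\|_{\rm F}^2=O(n).\tag{10}$$
By the inequalities of Jensen and Markov, $f$ is a $(D,C)$-decoder with probability at least $1-\epsilon$. The constants are uniform over the neighborhood.

### 5.4 The error of the decoder

Lemma 3 requires Lipschitz functions. Replace $g_k(u,\theta)$ by $g_k^\ell=g_k(\chi_\ell(u),\chi_\ell(\theta))$ in both (8) and (9), and call the output $f^\ell$. Write $O(\ell^{-\infty})$ for a quantity that decays faster than every power of $\ell$, uniformly in $n$. By Gaussian tail bounds, the constants in (9) change by $O(\ell^{-\infty})$.

Apply Lemma 3 with $M=r(AA^\top)-\mathrm{Id}$ and iterates $u^k-y$. The inputs $y-x^k$ have mean derivative zero, by the choice of $d_k$. So $\|y-f^\ell\|^2/n$ converges in probability to $\mathcal E_K+O(\ell^{-\infty})$.

By (10), the untruncated iterates obey $\mathbb E\|(g_k-g_k^\ell)(u^k,\theta^0)\|^2=O(\ell^{-\infty})\,n$. The Lipschitz constant of $g_k^\ell$ is polynomial in $\ell$. Induction on $k$ therefore gives
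$$\mathbb E\big[\|f-f^\ell\|^2\,\mathbf 1_{\|A\|\le1}\big]=O(\ell^{-\infty})\,n.$$
Since $\|A\|\to(1+\sqrt\kappa)/2<1$, letting $\ell\to\infty$ shows that $\|y-f\|^2/n\to\mathcal E_K$ in probability. By (10) the convergence also holds in $L^1$. Hence the error of $f$, which is the expectation given $(A,\theta^0)$, converges to $\mathcal E_K$ in probability. This proves Proposition 2. ∎

### 5.5 Proof of Theorem 1(a)

It suffices to prove the version with the ball. Rotate the columns of $W$ so that $\beta^0$ corresponds to $\eta=(\gamma,0,\dots,0)$. Fix $\epsilon>0$, take $D$ and $C$ from Proposition 2, and let $\delta$ be small. With $m=p-2$, set
$$\gamma_n^2=\gamma^2-\frac{\delta^2m}{4n},\qquad\eta=\Big(\gamma_n,\frac b{2\sqrt n}\Big),\qquad b\sim\pi_\delta.$$
Then $W\eta=\theta^0+Ab$. Here $\theta^0$ is $\gamma_n$ times the first column of $W$, and $A$ consists of the other columns divided by $2\sqrt n$.

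We have $\|\eta\|^2=\gamma^2+O_{\mathbb P}(n^{-1/2})$. So for small $\delta$, with probability tending to one, the parameters $(0,\eta)$ and $(t,\eta)$ lie in the ball and in $\mathcal B_n(0)$ and $\mathcal B_n(t)$ respectively.

The prior does not depend on $X$. Conditional level $\alpha$ thus implies that the left side of (4) tends to zero in mean over $W$. With probability at least $1-\epsilon-o(1)$, the matrix $W$ therefore lies in a set on which Proposition 2 applies and (4) holds at a common rate. Theorem 2 holds for every deterministic sequence, and hence uniformly on these sets. Averaging over $W$, the limiting average power is at most
$$\Phi\big(|t|\sqrt{I_*+\epsilon+C'\delta}-z_\alpha\big)+\epsilon.$$
The worst-case power is at most the average power plus $o(1)$. Let $\delta\to0$ and then $\epsilon\to0$. ∎

## 6 An efficient test

### 6.1 Construction

Suppose for the moment that $\gamma$ is known. Let $M=(P-\kappa\,\mathrm{Id})/(1-\kappa)$. From a starting point $z^0=\vartheta\in V$, iterate
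$$\psi^k=y-\sigma\big(z^k+q_k(y-\tfrac12)\big),\qquad z^{k+1}=M\big(z^k+\psi^k/I_k\big).\tag{11}$$
Denote the output by $\psi^k(\vartheta,y)$. Let $\Pi_y$ be the probability measure on $V$ with density proportional to
$$\exp\Big(y^\top\vartheta-\sum_i\rho(\vartheta_i)-\frac{\kappa\|\vartheta\|^2}{2\gamma^2}\Big).$$
For an integer $K$, put
$$\bar\psi=\int\psi^K(\vartheta,y)\,\Pi_y(d\vartheta),\qquad\hat\psi=(\mathrm{Id}-P)\bar\psi.$$

In the actual procedure, $\gamma$ is replaced by the positive solution $\hat\gamma$ of the moment equation
$$\frac1n\big\|P(y-\tfrac12)\big\|^2=\frac\kappa4+(1-\kappa)\big(\mathbb E[G\sigma(\hat\gamma G)]\big)^2,\tag{12}$$
or by $1$ if there is none. The number of iterations $K=K_n$ grows slowly. With $\hat\tau^2=\|(\mathrm{Id}-P)X_{\cdot1}\|^2/(n-p+1)$, the statistics of Theorem 1(b) are
$$\hat\beta_1=\frac{X_{\cdot1}^\top\hat\psi}{\hat\tau^2\|\hat\psi\|^2},\qquad\hat s=\frac1{\hat\tau\|\hat\psi\|}.$$

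### 6.2 The iteration forgets its starting point

We first describe the iteration started at the truth.

**Lemma 6.** *Let $\theta$ be rotationally invariant, with $\|\theta\|^2/n\to\gamma^2$ in probability. Given $\theta$, let $V$ be uniform among the $(p-1)$-dimensional subspaces containing $\theta$. Given $(\theta,V)$, let $y$ and $y'$ be independent response vectors with log-odds $\theta$. Write $\psi^k=\psi^k(\theta,y)$ and $\psi'^k=\psi^k(\theta,y')$. Then:*

*(i) $\langle\psi^k,\psi^l\rangle/n\to I_{\max(k,l)}$ and $\langle\psi^k,\psi'^l\rangle/n\to0$ in probability.*

*(ii) $\|P\psi^K\|^2/n\le q_{K+1}-q_K+o_{\mathbb P}(1)$.*

*(iii) $\limsup_n\mathbb E\|\nabla_\vartheta\psi^K(\theta,y)\|_{\rm F}^2/n\le\kappa\prod_{k<K}\mathcal V'(q_k)$, the gradient being taken along $V$.*

The proof is in Appendix B. The hypotheses hold under the null, with $\theta=W\eta$, whenever $\|\eta\|\to\gamma$.

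**Lemma 7.** *Fix $K$. Under the null, along every sequence with $\|\eta\|\to\gamma$,*
$$\limsup_n\frac1n\mathbb E\big\|\hat\psi-\psi^K(\theta,y)\big\|^2\le2\epsilon_K^2,\qquad\epsilon_K^2=q_{K+1}-q_K+\gamma^2\prod_{k<K}\mathcal V'(q_k).$$

*Proof.* Compute $\bar\psi$ first with the true $\gamma$. Consider the auxiliary model in which $\theta\mid V\sim\mathcal N(0,\gamma^2P/\kappa)$. It satisfies the hypotheses of Lemma 6, and in it $\Pi_y$ is the law of $\theta$ given $(V,y)$. Lemma 2 and Lemma 6(iii) give
$$\limsup_n\frac1n\mathbb E\big\|\bar\psi-\psi^K(\theta,y)\big\|^2\le\gamma^2\prod_{k<K}\mathcal V'(q_k).\tag{13}$$

In both the auxiliary and the actual model, $\theta$ has a uniform direction in $V$ and an independent norm. We can thus couple the models with the same $V$, so that the predictors, and hence the responses, are at mean squared distance $o(n)$. The map $\psi^K$ is $O(1)$-Lipschitz in $(\vartheta,y)$. The map $\bar\psi$ is $O(1)$-Lipschitz in $y\in[0,1]^n$, because its Jacobian
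$$\int\nabla_y\psi^K\,d\Pi_y+\operatorname{Cov}_{\Pi_y}(\psi^K,\vartheta)$$
is bounded by Lemma 2. So (13) holds in the actual model.

Next, $\hat\gamma$ is consistent. Indeed, $P-\theta\theta^\top/\|\theta\|^2$ projects onto a uniform subspace of $\theta^\perp$, independent of $y$ given $\theta$. The left side of (12) therefore converges to its right side evaluated at $\gamma$, and the right side is strictly increasing.

Also, $\bar\psi$ is locally $O(\sqrt n)$-Lipschitz in $\gamma$. The dependence through $q_k$ and $I_k$ is smooth, and involves only vectors with bounded entries. The dependence through $\Pi_y$ contributes a multiple of $\operatorname{Cov}_{\Pi_y}(\psi^K,\|\vartheta\|^2)$. By Lemma 2, its norm is of order at most $(\int\|\vartheta\|^2d\Pi_y)^{1/2}$. This is $O(\sqrt n)$, since integration by parts gives
$$\frac\kappa{\gamma^2}\int\|\vartheta\|^2d\Pi_y=p-1+\int\vartheta^\top(y-\sigma(\vartheta))\,d\Pi_y.$$
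As $\|\bar\psi\|\le\sqrt n$ always, (13) survives the substitution of $\hat\gamma$.

Finally, $\|\hat\psi-\psi^K\|\le\|\bar\psi-\psi^K\|+\|P\psi^K\|$. Apply Lemma 6(ii). ∎

### 6.3 Proof of Theorem 1(b)

*Choice of $K_n$.* Work first under the null. Let $y'$ be a second response vector drawn from the same design, and let $\hat\psi'$ be computed from it. Note that $\psi^0=y-\sigma(\theta)$. Consider the Gram matrix of $(\hat\psi,\psi^0,\hat\psi',\psi'^0)/\sqrt n$. By Lemmas 6 and 7, its expected distance from
$$\operatorname{diag}(\Gamma_K,\Gamma_K),\qquad\Gamma_K=\begin{pmatrix}I_K&I_K\\I_K&I_0\end{pmatrix},$$
is at most $C_0\epsilon_K+o(1)$, for an absolute constant $C_0$.

This holds along every sequence with $\|\eta\|\to\gamma$, and $\Gamma_K$ and $\epsilon_K$ are continuous in $\gamma$. So there is $n_K$ such that, for $n\ge n_K$, the $o(1)$ term is at most $1/K$ whenever $\gamma\in[1/K,K]$ and $|\|\eta\|^2-\gamma^2|\le2n^{-1/4}$. Let $K_n\to\infty$ so slowly that $n\ge n_{K_n}$ for large $n$. This choice does not involve $\gamma$.

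If $\kappa\le\kappa_c(\gamma)$, Lemma 1(iii) gives $\epsilon_K\to0$ and $I_K\to I_*$. The Gram matrix then converges in probability to $\operatorname{diag}(\Gamma_*,\Gamma_*)$, where $\Gamma_*=\lim\Gamma_K$.

*The conditional law under the null.* Put $S=\xi^\top\hat\psi/\sqrt n$ and $S_0=\xi^\top\psi^0/\sqrt n$, and define $S',S_0'$ from $y'$. The vector $\xi$ is independent of $(W,y,y')$. Hence $(S,S_0)$ and $(S',S_0')$ converge jointly to two independent $\mathcal N(0,\Gamma_*)$ vectors.

We now argue with two replicas, as in [25]. For bounded continuous $g$, the first two moments of $\mathbb E[g(S,S_0)\mid X]$ are $\mathbb Eg(S,S_0)$ and $\mathbb E[g(S,S_0)g(S',S_0')]$. Its variance therefore vanishes, and
$$\mathbb E[g(S,S_0)\mid X]\xrightarrow{\ \mathbb P\ }\int g\,d\mathcal N(0,\Gamma_*).\tag{14}$$

*The conditional law under the alternative.* As in (7), the likelihood ratio $L$ of $(t,\eta)$ against $(0,\eta)$ obeys $\log L=tS_0-t^2I_0/2+o_{\mathbb P}(1)$. Its limit in law has mean one, so $L$ is uniformly integrable and the alternative is contiguous to the null.

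For bounded continuous $g$, we have $\mathbb E_{t,\eta}[g(S)\mid X]=\mathbb E_{0,\eta}[g(S)L\mid X]$. By uniform integrability, $L$ can be approximated in $L^1$ by truncations of $e^{tS_0-t^2I_0/2}$, to which (14) applies. Tilting $\mathcal N(0,\Gamma_*)$ in this way shows that the law of $S$ given $X$ converges in probability to $\mathcal N(tI_*,I_*)$.

Contiguity gives $\|\hat\psi\|^2/n\to I_*$, and $\hat\tau/\tau\to1$ by the law of large numbers. Since $\hat\psi\perp V$, (5) gives $X_{\cdot1}^\top\hat\psi=\sqrt n\,\tau S$. Hence
$$\sqrt n\,\tau\hat\beta_1=S/I_*+o_{\mathbb P}(1),\qquad n\tau^2\hat s^2=1/I_*+o_{\mathbb P}(1),$$
which is the claim. ∎

## 7 Discussion

In the proportional regime, the classical guarantee of validity given the design can be kept, with power at the usual scale, exactly when $\kappa\le\kappa_c(\gamma)$. The price is that the Fisher information must be replaced by $I_*$. Whatever part of the responses a low-degree decoder can recover from the nuisance sufficient statistic is unavailable as evidence. Our results have limits, which suggest several questions.

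* The upper bound on power holds for typical fixed designs, by Corollary 1(i). The matching test is shown to be valid for each $\beta$ on most designs. We do not know whether $I_*$ can be attained by a test that is valid for all $\beta$ simultaneously on one typical design.

* The results are asymptotic. We give no rate of convergence and no explicit $K_n$. Above $\kappa_c$ we rule out power at the scale $n^{-1/2}$, but we do not find the scale at which tests with exact size become powerful. Nor do we quantify the power gained by tolerating a small fixed excess in conditional size.

* Theorem 2 covers every nuisance design, but we prove it sharp only for Gaussian ones. It would be valuable to know whether low-degree decoding determines the efficient information in general. The probit model, which has no comparable sufficient statistic, is also open.

## Appendix A. Proofs for the scalar model

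**Proof of Lemma 1.** By sufficiency, $\mu_q=\mathbb E[Y\mid\Theta,(sY+B_s)_{s\le q}]$. So $\mu_q$ is a martingale and $v_q$ is the conditional variance of $Y$. This gives the first three identities in (i). Gaussian integration by parts gives $\mathbb E[B_{q'}\Psi_q]=-\min(q,q')I(q)$ for all $q,q'$. Hence, for $q\le q'$,
$$\mathbb E\zeta_q\zeta_{q'}=q-q-q+\frac{I(q')}{I(q)I(q')}=a(q).$$

For (ii), smoothness follows from the heat equation, since all derivatives of $\sigma$ are bounded. By Itô's formula, the quadratic variation of $\mu$ grows at rate $v_q^2$. Thus $I'(q)=-\mathbb Ev_q^2$ and $a'(q)=\mathbb Ev_q^2/I(q)^2-1$. This equals $\mathbb E(1-v_q/I(q))^2$, which is positive because $v_q$ is not constant.

For (iii), rounding $Y+B_q/q$ to $\{0,1\}$ shows that $I(q)\le\Phi(-\sqrt q/2)$. In particular, $qI(q)\to0$. The map $\mathcal V$ is increasing, and $\mathcal V(q)-q$ has the sign of $\kappa-qI(q)$. Therefore $q_k\uparrow q_*$ and $I_k\downarrow I_*$.

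Suppose that $q_*<\infty$. The mean value theorem gives $q_{k+2}-q_{k+1}=\mathcal V'(\tilde q_k)(q_{k+1}-q_k)$ with $\tilde q_k\in[q_k,q_{k+1}]$. The function $\log\mathcal V'$ is Lipschitz on $[0,q_*]$, and $\sum_k(\tilde q_k-q_k)\le q_*$. Hence, uniformly in $K$,
$$\prod_{k<K}\mathcal V'(q_k)\lesssim\prod_{k<K}\mathcal V'(\tilde q_k)=\frac{q_{K+1}-q_K}{q_1}\to0.\qquad∎$$

**Proof of Proposition 1.** Let $q$ attain $\kappa_c$, and let $s$ attain $\kappa_{\rm MLE}$. Predict $Y$ by clipping $Y+B_q/q+s\Theta/\sqrt q$ to $[0,1]$. The variable $G=-(2Y-1)B_q/\sqrt q$ is standard normal and independent of $(Y,\Theta)$. The absolute error of the predictor is $\min\{1,(G-s(2Y-1)\Theta)_+/\sqrt q\}$. Therefore
$$\kappa_c=qI(q)\le\mathbb E\min\big\{q,(G-s(2Y-1)\Theta)_+^2\big\}<\kappa_{\rm MLE}.\qquad∎$$

## Appendix B. Proof of Lemma 6

Put $e^k=z^k-\theta$. Since $M\theta=\theta$, the iteration (11) reads
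$$e^0=0,\qquad e^{k+1}=M\zeta^k,\qquad\zeta^k=e^k+\psi^k/I_k,$$
and likewise for $y'$. Let $\omega\sim\mathcal N(0,\mathrm{Id})$ be independent of everything else, and put $v^k=\sigma'(z^k+q_k(y-\frac12))$. The derivative of $z^k$ with respect to the starting point, in the direction $P\omega$, obeys
$$\dot z^0=\kappa\omega+(1-\kappa)M\omega,\qquad\dot z^{k+1}=M\big[(1-v^k/I_k)\,\dot z^k\big].$$

*Two temporary modifications.* Write $V=\operatorname{span}(\theta)+V'$, where $V'$ is a uniform $(p-2)$-dimensional subspace independent of $(\theta,y,y',\omega)$. Let $P'$ project onto $V'$. In the recursions for $e^k$, $e'^k$ and $\dot z^k$, replace $M$ by $M'=(P'-\kappa\,\mathrm{Id})/(1-\kappa)$. Also replace $\dot z^k$ inside the bracket by $\chi_\ell(\dot z^k)$.

*State evolution.* We apply Lemma 3 to the three modified recursions jointly, with $\varsigma=\kappa/(1-\kappa)$ and side information $(\theta,y,y',\omega)$. By induction, the limits are as follows.

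* The limit of $(e^k)$ is $(B_{q_k})$. Indeed, $\zeta^k$ has mean derivative $1-\mathbb Ev_{q_k}/I_k=0$. By Lemma 1(i), $\varsigma\,\mathbb E\zeta_{q_k}\zeta_{q_l}=q_{k+1}$ for $k\le l$.

* The limit of $(e'^k)$ is an independent copy. The inputs of the two runs are centered and independent given $\Theta$, so they are uncorrelated.

* The limit $\dot Z_k$ of $\dot z^k$ is centered Gaussian, and independent of both runs and of $(\Theta,Y,Y')$. Its input is a product of two independent centered factors. That input thus has mean derivatives zero and is uncorrelated with the inputs of both runs. Moreover $\mathbb E\dot Z_0^2=\kappa^2+(1-\kappa)^2\varsigma=\kappa$, and Lemma 1(ii) gives $\mathbb E\dot Z_{k+1}^2\le\mathcal V'(q_k)\,\mathbb E\dot Z_k^2$.

*Removing the modifications.* Let $x$ be any of the inputs above, including $\omega$. The limits of $x$ and $M'x$ are centered given $\Theta$. Hence
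$$\theta^\top(\mathrm{Id}-P')x=(1-\kappa)\,\theta^\top(x-M'x)=o_{\mathbb P}(n).$$
The matrix $P-P'$ projects onto $(\mathrm{Id}-P')\theta$, whose norm is of order $\sqrt n$. So $\|(M-M')x\|=o_{\mathbb P}(\sqrt n)$. The recursions are Lipschitz, so the same limits hold with $M$.

The recursion for $\dot z^k$ is linear, with bounded coefficients. Removing $\chi_\ell$ therefore changes $\dot z^K$ by at most a constant times $\sum_{k<K}\|\dot z^k-\chi_\ell(\dot z^k)\|$, evaluated along the truncated run. After division by $\sqrt n$, this vanishes as $n\to\infty$ and then $\ell\to\infty$.

*Conclusion.* Part (i) now follows from Lemma 1(i). For (ii), $PM=P$ gives $P\psi^K=I_KP(e^{K+1}-e^K)$, while $\|e^{K+1}-e^K\|^2/n\to q_{K+1}-q_K$ and $I_K\le1$. For (iii), note that
$$\mathbb E\|\nabla_\vartheta\psi^K\|_{\rm F}^2=\mathbb E\|v^K\dot z^K\|^2\le\mathbb E\|\dot z^K\|^2.$$
We have shown that $\|\dot z^K\|^2/n\le\kappa\prod_{k<K}\mathcal V'(q_k)+o_{\mathbb P}(1)$. The bound passes to expectations because $\|\dot z^K\|\lesssim\|\omega\|$. ∎
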